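\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cQ{{\mathcal Q}}
\def\tO{\widetilde{O}}
\def\le{\leqslant}
\def\ge{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\title[Primality testing in essentially quartic time]
{Deterministic primality testing in essentially quartic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm which decides whether an integer $n$ is prime in $(\log n)^{4+o(1)}$ bit operations. This improves the exponent $6$ of Lenstra \& Pomerance \cite{LP}. The exponent $4$ had been reached by Miller \cite{Mi} under the generalized Riemann hypothesis, and by Bernstein \cite{Be} and Mih\u{a}ilescu \& Avanzi \cite{MA} with the help of random choices. The proof of correctness is elementary. The bound for the running time uses an upper bound sieve and the recent theorem \cite{OPD} that, for each $\theta>0$, a positive proportion of the primes $r\le x$ have $r-1$ free of prime factors above $x^\theta$. With Friedlander's theorem \cite{Fr} in place of \cite{OPD}, the same proof gives the exponent $5.82$.
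\end{abstract}
\maketitle

\section{Introduction}

How quickly can one decide, with certainty, whether a given integer $n$ is prime? In 1976, Miller \cite{Mi} showed that the generalized Riemann hypothesis (GRH) yields a deterministic test which runs in time
\begin{equation}\label{quartic}
(\log n)^{4+o(1)}.
\end{equation}
Time is always measured in bit operations, and we reserve the letters $p$, $q$, $r$, $s$ and $\ell$ for primes. Without any hypothesis, Adleman, Pomerance \& Rumely \cite{APR} reached $(\log n)^{O(\log\log\log n)}$. The first polynomial bound was found by Agrawal, Kayal \& Saxena \cite{AKS}, whose exponent is $15/2$. Lenstra \& Pomerance \cite{LP} replaced the roots of unity of \cite{AKS} by Gaussian periods and obtained
\begin{equation}\label{sextic}
(\log n)^{6}(\log\log n)^{O(1)}.
\end{equation}
To our knowledge the exponent in \eqref{sextic} has not been lowered since, and it has remained an open problem to achieve \eqref{quartic} deterministically without the GRH.

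More is known if random choices are allowed. Berrizbeitia \cite{Ber} discovered that for certain $n$ the many congruences of \cite{AKS} can be replaced by very few congruences in a Kummer extension. His idea was developed by Cheng \cite{Ch}, and was extended to all $n$ by Bernstein \cite{Be} and by Mih\u{a}ilescu \& Avanzi \cite{MA}. This gives primality proofs in expected time \eqref{quartic}. Randomness is used to find a small extension of $\Z/n\Z$ and a power non-residue in it.

Two recent developments bear on the problem without resolving it. Dirichlet $L$-functions are shown in \cite{OQRH} to have no zeros with $\Re s>7/8$. In Miller's test, however, a zero-free half-plane $\Re s>\sigma$ leads to the exponent $2+1/(1-\sigma)$, which is $10$ for $\sigma=7/8$. Agrawal's conjecture, which would have given the exponent $3$ (see \cite{AKS}), is refuted in \cite{Wi}.

We remove the random choices from the Kummer approach. Our analytic input concerns shifted primes: we need a positive proportion of the primes $r\le x$ to have $r-1$ free of prime factors above $x^\theta$. This property is formulated in Section \ref{shifted} as Hypothesis \ref{hyp}.

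\begin{theorem}\label{main}
The deterministic algorithm of Section \ref{algorithm} decides correctly, for every integer $n\ge2$, whether $n$ is prime. If Hypothesis \ref{hyp} holds for some $0<\theta<1$, then its running time is at most
$$
(\log n)^{4+6\theta+o(1)}
$$
as $n\to\infty$.
\end{theorem}

The algorithm does not depend on $\theta$. The Poisson--Dirichlet law for shifted primes, proved in the preprint \cite{OPD} of OpenAI, gives Hypothesis \ref{hyp} for every $\theta>0$. We therefore obtain our main result.

\begin{corollary}\label{cor}
The primality of $n$ can be decided deterministically in time $(\log n)^{4+o(1)}$.
\end{corollary}

This is our only use of \cite{OPD}, and it is not needed to improve on \eqref{sextic}. Friedlander \cite{Fr} proved Hypothesis \ref{hyp} for all $\theta>1/(2\sqrt{e})$, so that his result and Theorem \ref{main} already give the exponent
$$
4+3/\sqrt{e}<5.82 .
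$$
In both cases we give no explicit bound for the term $o(1)$, whereas the estimate \eqref{sextic} is effective.

The arithmetic part of the proof is a statement about arbitrary integers $n$. Put $L:=\lceil \log n/\log 2\rceil$. Let $\cQ(n)$ be the set of odd primes $q$ for which there is a prime $r$ with
\begin{equation}\label{witness}
r\le L^2,\qquad r\nmid n,\qquad r\equiv1\ ({\rm mod}\ q),\qquad n^{(r-1)/q}\not\equiv1\ ({\rm mod}\ r),
\end{equation}
and for $d\ge1$ let
$$
\cQ(n,d):=\{q\in\cQ(n) : (q-1)\mid d,\ q\nmid d\}.
$$

\begin{theorem}\label{aux}
Suppose that Hypothesis \ref{hyp} holds for some $0<\theta<1$, and let $\varepsilon>0$ and $A>0$. For every integer $n\ge n_0(\theta,\varepsilon,A)$ there is a positive integer $d\le L^{\theta+\varepsilon}$ such that
$$
\prod_{q\in\cQ(n,d)}q>L^A .
$$
\end{theorem}

Pairs $(q,r)$ as in \eqref{witness} are the building blocks of \cite{LP}, while primes $q$ with $(q-1)\mid d$ are used in \cite{APR} and \cite{Be}. Theorem \ref{aux} shows that the two conditions can be imposed together. If $n$ is prime, the first condition makes a Gauss sum of conductor $r$ produce an explicit $q$-th power non-residue. The second ensures that the $q$-th roots of unity, for all these $q$ at once, lie in the field with $n^d$ elements.

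We do not construct this field. In Section \ref{gauss} we build instead a ring of rank at most $d^2$ over $\Z/n\Z$ which contains the required roots of unity. A single congruence in a Kummer extension of this ring then decides whether $n$ is prime.

We write $\tO(T)$ for $O\big(T(\log 2T)^C\big)$, with absolute and effective constants. We denote by $\Phi_m$ the $m$-th cyclotomic polynomial and put $\zeta_m:=\exp(2\pi i/m)$. All rings are commutative.

\section{The Kummer criterion}\label{kummer}

The following criterion is a variant of the one in \cite{Be}, and its proof follows \cite{AKS}, \cite{Ber} and \cite{Be}. We give the details because we need a version in which the rank of the ring $R$ plays no role.

\begin{proposition}\label{criterion}
Let $n\ge2$ and $d\ge1$ be integers, and put $N:=n^d$. Let $D$ be a square-free integer such that
\begin{equation}\label{condD}
(D,n)=1,\qquad D>(2dL)^2,\qquad (q-1)\mid d\quad\text{for all } q\mid D,
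\end{equation}
so that $D\mid N-1$. Let $R$ be a non-zero $\Z/n\Z$-algebra which is free of finite rank. For each $q\mid D$, let $\xi_q\in R$, and let $\rho_q$ be an element of the subring generated by $\xi_q$, such that
\begin{equation}\label{condxi}
\Phi_q(\xi_q)=0,\qquad \rho_q^{(N-1)/q}\in\{\xi_q,\xi_q^2,\dots,\xi_q^{q-1}\}.
\end{equation}
Put $\rho:=\prod_{q\mid D}\rho_q^{D/q}$. If
\begin{equation}\label{congruence}
(X-1)^N=X^N-1\qquad\text{in } R[X]/(X^D-\rho),
\end{equation}
then $n$ is a power of a prime.
\end{proposition}

\begin{proof}
Let $p\mid n$ and put $P:=p^d$. By \eqref{condD} we have $N\equiv P\equiv1\ ({\rm mod}\ D)$. Since $R$ is free and non-zero, $R/pR$ is a non-zero finite ring, and there is a homomorphism $R\to\overline{\F}_p$. We use the same letters for elements of $R$ and for their images.

As $p\nmid D$, the element $\xi_q\in\overline{\F}_p$ has order $q$. Hence, by \eqref{condxi},
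$$
\zeta:=\rho^{(N-1)/D}=\prod_{q\mid D}\rho_q^{(N-1)/q}
$$
has order $D$. In particular $\rho\ne0,1$. We also have $\xi_q^P=\xi_q$ for every $q\mid D$, and therefore $\rho^P=\rho$. Thus $\zeta':=\rho^{(P-1)/D}$ is a $D$-th root of unity.

Let $S\subset\overline{\F}_p$ be the set of the $D$ roots of $X^D-\rho$. It is stable under multiplication by $\zeta$ and $\zeta'$, and it does not contain $1$. For every $\alpha\in S$ we have
$$
\alpha^N=\zeta\alpha,\qquad \alpha^P=\zeta'\alpha,\qquad
(\alpha-1)^N=\alpha^N-1,\qquad(\alpha-1)^P=\alpha^P-1 .
$$
The third identity comes from \eqref{congruence}, and the fourth holds because $P$ is a power of the characteristic. By induction, if $m=N^aP^b$ with $a,b\ge0$, then
\begin{equation}\label{introspective}
\alpha^m=\zeta^a\zeta'^{\,b}\alpha,\qquad(\alpha-1)^m=\alpha^m-1\qquad(\alpha\in S).
\end{equation}

Fix $\alpha\in S$. For each proper subset $I$ of $\Z/D\Z$, define
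$$
f_I(X):=\prod_{i\in I}(\zeta^iX-1).
$$
Then $f_I(\alpha)\ne0$. Applying \eqref{introspective} to the elements $\zeta^i\alpha$, and using $m\equiv1\ ({\rm mod}\ D)$, we get
\begin{equation}\label{fI}
f_I(\alpha)^m=f_I(\zeta^a\zeta'^{\,b}\alpha).
\end{equation}
If $f_I(\alpha)=f_J(\alpha)$, then \eqref{fI} with $b=0$ shows that $f_I$ and $f_J$ agree at the $D$ points $\zeta^a\alpha$. Their degrees are less than $D$, so $f_I=f_J$ and $I=J$. The $f_I(\alpha)$ are therefore $2^D-1$ distinct non-zero elements of $\overline{\F}_p$.

There are more than $D$ pairs of integers $(a,b)$ with $0\le a,b\le\sqrt D$. Two distinct pairs $(a,b)$ and $(a',b')$ thus give the same value of $\zeta^a\zeta'^{\,b}$. Put $m:=N^aP^b$ and $m':=N^{a'}P^{b'}$. By \eqref{fI}, we have $f_I(\alpha)^{|m-m'|}=1$ for every $I$. On the other hand, \eqref{condD} gives
$$
1\le m,m'\le N^{2\sqrt D}\le 2^{2dL\sqrt D}<2^D,
$$
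so that $|m-m'|<2^D-1$. This forces $m=m'$. Since the two pairs are distinct, it follows that $a\ne a'$ and that $n$ is a power of $p$.
\end{proof}

\section{Gauss sums and roots of unity}\label{gauss}

We now explain how to produce $R$, $\xi_q$ and $\rho_q$ when $n$ is prime.

Let $\ell$ be an odd prime, and let $\chi$ be a character modulo $\ell$ of order $m\ge2$. The Gauss and Jacobi sums are
$$
g(\chi):=\sum_{a=1}^{\ell-1}\chi(a)\zeta_\ell^a,\qquad
J(\chi,\chi^i):=\sum_{a=2}^{\ell-1}\chi(a)\chi^i(1-a).
$$
Define the following elements of $\Z[\zeta_m]$:
$$
J_j(\chi):=\prod_{i=1}^{j-1}J(\chi,\chi^i)\quad(1\le j\le m-1),\qquad
G(\chi):=\chi(-1)\,\ell\,J_{m-1}(\chi).
$$
We use the classical identities \cite[Chapter 8]{IR}
\begin{equation}\label{gaussid}
g(\chi)^j=J_j(\chi)\,g(\chi^j)\quad(1\le j\le m-1),\qquad g(\chi)^m=G(\chi).
\end{equation}
We also have $|g(\chi)|^2=\ell$, and $|J(\chi,\chi^i)|^2=\ell$ for $1\le i\le m-2$. In particular $g(\chi)$, $J_j(\chi)$ and $G(\chi)$ become units when $\ell$ is inverted.

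The first lemma supplies the non-residues. It is the congruence on which the test of \cite{APR} is based.

\begin{lemma}\label{nonresidue}
Let $n$ be prime, let $q\in\cQ(n,d)$ with $q\ne n$, and let $r$ satisfy \eqref{witness}. If $\psi$ is a character modulo $r$ of order $q$, then there is an integer $c$ with $1\le c\le q-1$ such that
$$
G(\psi)^{(n^d-1)/q}\equiv\zeta_q^{\,c}\pmod{n\Z[\zeta_q]} .
$$
\end{lemma}

\begin{proof}
The integer $N=n^d$ is a power of the prime $n$, and $\psi^N=\psi$ because $N\equiv1\ ({\rm mod}\ q)$. Hence, in $\Z[\zeta_{qr}]$,
$$
g(\psi)^N\equiv\sum_{a=1}^{r-1}\psi(a)\zeta_r^{aN}=\psi(n)^{-d}g(\psi)\pmod n .
$$
Since $g(\psi)$ is invertible modulo $n$, \eqref{gaussid} gives $G(\psi)^{(N-1)/q}\equiv\psi(n)^{-d}$. Both sides lie in $\Z[\zeta_q]$, and $n\Z[\zeta_{qr}]\cap\Z[\zeta_q]=n\Z[\zeta_q]$. Finally $\psi(n)\ne1$ by \eqref{witness}, and $q\nmid d$, so $\psi(n)^{-d}$ has order $q$.
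\end{proof}

The second lemma is Gauss's expression of $\zeta_q$ by radicals, stated over an arbitrary ring.

\begin{lemma}\label{radicals}
Let $q$ be an odd prime with $(q-1)\mid d$ and $q\nmid d$, and let $\chi$ be a character modulo $q$ of order $q-1$. Put $\Lambda:=\Z[\zeta_d,1/(dq)]$ and
$$
F_\chi(Y):=\frac1{q-1}\bigg(-1+\sum_{j=1}^{q-2}\frac{Y^j}{J_j(\chi)}\bigg)\in\Lambda[Y].
$$
If $\gamma$ is an element of a $\Lambda$-algebra and $\gamma^{q-1}=G(\chi)$, then $\Phi_q(F_\chi(\gamma))=0$.
\end{lemma}

\begin{proof}
By \eqref{gaussid} and the orthogonality of characters,
$$
F_\chi(g(\chi))=\frac1{q-1}\sum_{j=0}^{q-2}\sum_{a=1}^{q-1}\chi^j(a)\zeta_q^a=\zeta_q .
$$
Since $q\nmid d$, the number $\zeta_q$ has degree $q-1$ over $\Q(\zeta_d)$. So $Y^{q-1}-G(\chi)$ is the minimal polynomial of $g(\chi)$ over this field, and it divides $\Phi_q(F_\chi(Y))$. As it is monic, the quotient belongs to $\Lambda[Y]$. We may therefore substitute $\gamma$ for $Y$.
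\end{proof}

Adjoining one radical for each $q\mid D$ would give a ring of rank at least $\varphi(D)$, which is much too large. The next lemma shows that one radical serves for all $q$. We compute discrete logarithms by the method of Pohlig \& Hellman \cite{PH}, as if our ring were a field, and pass to a quotient whenever a zero divisor appears. Such comparisons of radicals were used by Lenstra \cite{Le} to find isomorphisms between finite fields, and by Ivanyos, Karpinski, R\'onyai \& Saxena \cite{IKRS} to split algebras with a non-cyclic group of automorphisms.

We use fast integer and polynomial arithmetic \cite[Chapters 8 and 9]{GG}. Let $h\in(\Z/n\Z)[Z]$ be monic of degree at most $d$, and consider rings
\begin{equation}\label{tower}
k=(\Z/n\Z)[Z]/(h),\qquad R=k[Y]/(Y^d-t),\qquad R[X]/(X^D-\rho),
\end{equation}
with $t\in k$ and $\rho\in R$. One multiplication in these rings takes time
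\begin{equation}\label{mult}
\tO(dL),\qquad \tO(d^2L),\qquad \tO(Dd^2L),
\end{equation}
respectively. Indeed, Kronecker substitution turns the product of two polynomials in $X,Y,Z$ into a product of integers. The substitutions $X^D=\rho$ and $Y^d=t$ require a bounded number of further products of comparable size, after which each coefficient is reduced modulo $h$.

\begin{lemma}\label{oneradical}
Let $n$ be prime, let $2\le d\le L$ with $n\nmid d$, and let $u_1,\dots,u_M$ be units of $\F_n[Z]/(\Phi_d)$. In time $\tO(Md^3L^3)$ one can find deterministically a monic non-constant divisor $h$ of $\Phi_d$ in $\F_n[Z]$, an element $t$ of $k=\F_n[Z]/(h)$, and elements $\gamma_1,\dots,\gamma_M$ of $R=k[Y]/(Y^d-t)$ such that
$$
\gamma_i^d=u_i\qquad(1\le i\le M).
$$
\end{lemma}

\begin{proof}
We start with $h=\Phi_d$. Whenever a proper factor of $h$ is found, we replace $h$ by this factor or by its cofactor, whichever has the smaller degree, and start again. This happens $O(\log d)$ times.

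The ring $k$ is a product of finite fields. Each of them is generated by the image of $Z$, which has order $d$. So the order of every unit of $k$ divides
$$
U:=n^{\varphi(d)}-1=U_0\prod_{s\mid d}U_s,
$$
where $(U_0,d)=1$ and $U_s$ is a power of the prime $s$. Let $\epsilon_0$ and $\epsilon_s$ $(s\mid d)$ be the integers in $[0,U)$ which are $1$ modulo the factor with the same index and $0$ modulo the other factors. Their sum is $1$ modulo $U$. The order of $u_i^{\epsilon_0}$ divides $U_0$, and the order of $u_i^{\epsilon_s}$ divides $U_s$.

Fix $s\mid d$, and let $\omega\in k$ be the image of $Z^{d/s}$. If $\alpha\in k^\times$ has order $s$, then
$$
\prod_{a=0}^{s-1}(\alpha-\omega^a)=\alpha^s-1=0 .
$$
If no factor vanishes, one of them is a non-zero non-unit, and its greatest common divisor with $h$ is a proper factor of $h$. We may therefore assume that each element of order $s$ which we meet is equal to $\omega^a$ for some $1\le a\le s-1$. We find $a$ by trial.

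Let $t_s$ be one of the elements $u_i^{\epsilon_s}$ of largest order, and let $s^v$ be this order. Suppose that $u\in k^\times$ has order $s^j$ with $1\le j\le v$. Write
$$
t_s^{\,s^{v-1}}=\omega^a,\qquad u^{s^{j-1}}=\omega^b,
$$
and choose $c$ with $ac\equiv b\ ({\rm mod}\ s)$. Then the order of $u\,t_s^{-cs^{v-j}}$ divides $s^{j-1}$. Starting from $u=u_i^{\epsilon_s}$ and repeating this step at most $v$ times, we obtain integers $0\le m_{i,s}<s^v$ with
$$
u_i^{\epsilon_s}=t_s^{\,m_{i,s}} .
$$

Once this has been done for all $s\mid d$, put
$$
t:=\prod_{s\mid d}t_s,\qquad m_i:=\sum_{s\mid d}\epsilon_sm_{i,s},\qquad
\gamma_i:=u_i^{\epsilon_0d'}\,Y^{m_i},
$$
where $1\le d'\le U_0$ and $dd'\equiv1\ ({\rm mod}\ U_0)$. Since $t^{\epsilon_s}=t_s$, we have
$$
\gamma_i^d=u_i^{\epsilon_0}\,t^{m_i}=u_i^{\epsilon_0}\prod_{s\mid d}u_i^{\epsilon_s}=u_i .
$$

For the running time, note that $\log U\ll dL$. For each pair $(i,s)$ there are $O(dL)$ steps. Each step, including the determination of the order of $u$ and the trials, takes $O(dL)$ multiplications in $k$. By \eqref{mult}, this gives $\tO(Md^3L^3)$ in total. Each restart requires at most $d$ applications of Euclid's algorithm, which take time $\tO(d^3L)$ altogether. The $\gamma_i$ are computed in time $\tO(Md^3L^2)$.
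\end{proof}

\section{The algorithm and proof of Theorem \ref{main}}\label{algorithm}

The input is an integer $n\ge2$. The algorithm stops as soon as it gives an answer.

\smallskip

{\bf Step 1.} If $n$ is a perfect power, answer ``composite''. If some prime $\ell\le L^2$ divides $n$, answer ``prime'' if $n=\ell$ and ``composite'' otherwise.

\smallskip

{\bf Step 2.} Compute $\cQ(n)$, together with a prime $r_q$ satisfying \eqref{witness} for each $q\in\cQ(n)$. Find the least $d\le L$ such that
$$
\prod_{q\in\cQ(n,d)}q>(2dL)^2 .
$$
If there is no such $d$, decide the primality of $n$ by trial division. Otherwise multiply the elements of $\cQ(n,d)$ in increasing order until the product first exceeds $(2dL)^2$. Call this product $D$, and put $N:=n^d$.

\smallskip

{\bf Step 3.} For each $q\mid D$, choose a character $\chi_q$ modulo $q$ of order $q-1$. Let $u_q$ be the image of $G(\chi_q)$ in $(\Z/n\Z)[Z]/(\Phi_d)$ under $\zeta_d\mapsto Z$. Run the procedure of Lemma \ref{oneradical} on the $u_q$. If one of its operations cannot be carried out, or if it exceeds the time bound which is valid for prime $n$, answer ``composite''. Otherwise it returns a ring $R$ as in \eqref{tower}, with $h$ monic and non-constant, and elements $\gamma_q\in R$. Put
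$$
\xi_q:=F_{\chi_q}\big(\gamma_q^{d/(q-1)}\big).
$$

\smallskip

{\bf Step 4.} For each $q\mid D$, choose a character $\psi_q$ modulo $r_q$ of order $q$. Let $\rho_q\in R$ be obtained by substituting $\xi_q$ for $\zeta_q$ in the Jacobi sums which define $G(\psi_q)$. If \eqref{condxi} fails for some $q$, answer ``composite''.

\smallskip

{\bf Step 5.} Put $\rho:=\prod_{q\mid D}\rho_q^{D/q}$. Answer ``prime'' if \eqref{congruence} holds, and ``composite'' if it does not.

\medskip

We first prove that the answer is correct. This is clear if it is given in Step 1 or Step 2. Suppose that Step 3 is reached. Then $n$ has no prime factor up to $L^2$, so it is coprime to $dD$, and \eqref{condD} holds. Moreover $d$ is even, because $D$ has an odd prime factor $q$ and $(q-1)\mid d$.

Assume that $n$ is prime. By Lemma \ref{oneradical}, Step 3 succeeds, and $\gamma_q^{d/(q-1)}$ is a $(q-1)$-th root of $G(\chi_q)$ in the $\Z[\zeta_d,1/(dq)]$-algebra $R$. Lemma \ref{radicals} gives $\Phi_q(\xi_q)=0$. Hence $\zeta_q\mapsto\xi_q$ defines a homomorphism $\Z[\zeta_q]/(n)\to R$, which sends $G(\psi_q)$ to $\rho_q$. Lemma \ref{nonresidue} now gives the second part of \eqref{condxi}. Finally \eqref{congruence} holds because $N$ is a power of the characteristic. So the answer is ``prime''.

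Conversely, assume that the answer ``prime'' is given in Step 5. The ring $R$ is free of positive rank over $\Z/n\Z$, and $\rho_q$ is a polynomial in $\xi_q$ with integer coefficients. Conditions \eqref{condxi} and \eqref{congruence} have been verified by the algorithm. By Proposition \ref{criterion}, $n$ is a prime power, and by Step 1 it is prime.

It remains to estimate the running time. Let $0<\varepsilon<1-\theta$. For large $n$ and $d\le L$ we have $L^5>(2dL)^2$. Theorem \ref{aux} with $A=5$ therefore shows that, for all large $n$, prime or not, the search in Step 2 succeeds with
\begin{equation}\label{dsmall}
d\le L^{\theta+\varepsilon}.
\end{equation}
Every element of $\cQ(n,d)$ is at most $d+1$, so
\begin{equation}\label{Dsmall}
D\le(d+1)(2dL)^2\ll d^3L^2 .
\end{equation}
In particular $D$ has $O(\log L)$ prime factors.

Steps 1 and 2 take time $\tO(L^3)$. Indeed, perfect powers are detected by bisection within this bound. For each prime $r\le L^2$, the reduction of $n$ modulo $r$, the factorization of $r-1$ by trial division and the tests \eqref{witness} take time $\tO(L)$. The search for $d$ involves $O(L^2)$ pairs $(d,q)$.

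The characters in Steps 3 and 4 have modulus at most $L^2$ and order at most $d+1$. For each of them, a primitive root and all the Jacobi sums, written as integer combinations of roots of unity, are found by direct enumeration in time $\tO(d^2L^2)$. The inverse of a Jacobi sum is its complex conjugate divided by the modulus. The images of these sums, and from them $u_q$, $\xi_q$ and $\rho_q$, are computed with $O(d^2)$ ring operations, each taking time $\tO(d^2L)$. The verification of \eqref{condxi} takes $O(dL)$ more such operations. Together with Lemma \ref{oneradical} and the inequality $d\le L$, this shows that Steps 3 and 4 take time $\tO(d^3L^3)$.

Step 5 requires $O(\log N)=O(dL)$ multiplications in $R[X]/(X^D-\rho)$. By \eqref{mult} and \eqref{Dsmall}, it takes time
$$
\tO(Dd^3L^2)=\tO(d^6L^4).
$$
This dominates the other steps. By \eqref{dsmall}, the total time is $\tO(L^{4+6\theta+6\varepsilon})$ for all large $n$. Since $\varepsilon$ is arbitrary, Theorem \ref{main} follows from Theorem \ref{aux}. \qed

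\section{Shifted primes and proof of Theorem \ref{aux}}\label{shifted}

Let $P^+(m)$ denote the largest prime factor of $m$, with $P^+(1)=1$.

\begin{hypothesis}\label{hyp}
There is a constant $c=c(\theta)>0$ such that
$$
\big|\{r\le x : P^+(r-1)\le x^\theta\}\big|\ge\frac{c\,x}{\log x}
$$
for all $x\ge x_0(\theta)$.
\end{hypothesis}

For $\theta>1/(2\sqrt e)$ this is the theorem of Friedlander \cite{Fr}; see also the introduction of \cite{AGP}. Theorem 1.1 of \cite{OPD} implies, as is noted in Section 1 of that paper, that for every fixed $0<\theta<1$
$$
\big|\{r\le x : P^+(r-1)\le x^\theta\}\big|\sim\varrho(1/\theta)\,\pi(x),
$$
where $\varrho$ is the Dickman function. Since $\varrho$ is positive, this gives Hypothesis \ref{hyp} for all such $\theta$.

We need two standard sieve estimates. The first is the Brun--Titchmarsh inequality \cite{MV}
\begin{equation}\label{BT}
\pi(x;m,1)\le\frac{2x}{\varphi(m)\log(x/m)}\qquad(1\le m<x).
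\end{equation}
The second states that, for $2\le w<z\le\sqrt y$,
\begin{equation}\label{sieve}
\big|\{y<q\le2y : \ell\nmid q-1\ \text{for all}\ w<\ell\le z\}\big|
\ll\frac{y}{\log y}\,\frac{\log w}{\log z}.
\end{equation}
It follows from Mertens' formula and the upper bound sieve \cite[Theorem 2.2]{HR}, applied to the integers of $(y,2y]$. One removes the class $0$ modulo each $\ell\le\sqrt y$, and also the class $1$ when $w<\ell\le z$.

We first show that $\cQ(n)$ contains many small primes. The argument, which compares the order of $n$ modulo $r$ with the factorization of $r-1$, is adapted from \cite{LP}.

\begin{lemma}\label{many}
Suppose that Hypothesis \ref{hyp} holds for some $0<\theta<1$. Let $0<\varepsilon\le1$ and put $x:=L^{1+\varepsilon}$. There are positive constants $\eta$ and $c_1$, depending only on $\theta$ and $\varepsilon$, such that
$$
\sum_{\substack{q\in\cQ(n)\\ x^\eta<q\le x^\theta}}\frac1q\ge c_1
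$$
for all $n\ge n_0(\theta,\varepsilon)$.
\end{lemma}

\begin{proof}
Put $\kappa:=\varepsilon/8$, and let $0<\eta<\min(\theta,1/4)$ be a constant to be chosen. Let $B(r)$ be the largest divisor of $r-1$ with no prime factor above $x^\eta$. We discard the primes $r\le x$ of the following three kinds.

(i) The primes $r$ which divide $n$, or modulo which $n$ has order at most $x^\kappa$. They all divide $n\prod_{j\le x^\kappa}(n^j-1)$. As $L\le x^{1-\varepsilon/2}$, their number is
$$
\ll x^{2\kappa}L\le x^{1-\varepsilon/4}.
$$

(ii) The primes $r$ such that $q^2\mid r-1$ for some $q>x^\eta$. Their number is at most $\sum_{q>x^\eta}x/q^2\ll x^{1-\eta}$.

(iii) The primes $r$ with $B(r)>x^\kappa$. We use \eqref{BT} when $\ell^j\le\sqrt x$, and the bound $\pi(x;\ell^j,1)\le x/\ell^j$ otherwise. This gives
$$
\sum_{r\le x}\log B(r)=\sum_{\ell\le x^\eta}\sum_{j\ge1}\pi(x;\ell^j,1)\log\ell
\ll\frac{x}{\log x}\sum_{\ell\le x^\eta}\frac{\log\ell}{\ell}+x^{1/2+\eta}\ll\eta x
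$$
for large $x$, with an absolute implied constant. So there are $O\big(\eta x/(\kappa\log x)\big)$ primes of this kind.

We now fix $\eta$ so small that the last quantity is at most $cx/(4\log x)$, where $c$ is the constant of Hypothesis \ref{hyp}. For large $n$, there remain at least $cx/(2\log x)$ primes $r\le x$ with $P^+(r-1)\le x^\theta$ which are of none of the three kinds.

Let $r$ be one of them. The order of $n$ modulo $r$ divides $r-1$ and exceeds $x^\kappa\ge B(r)$. It therefore has a prime factor $q$ with $x^\eta<q\le x^\theta$. Since $q^2\nmid r-1$, this order does not divide $(r-1)/q$. Moreover $q$ is odd and $r\le x\le L^2$, so $q\in\cQ(n)$. It follows from \eqref{BT} that
$$
\frac{cx}{2\log x}\le\sum_{\substack{q\in\cQ(n)\\ x^\eta<q\le x^\theta}}\pi(x;q,1)
\le\frac{4x}{(1-\theta)\log x}\sum_{\substack{q\in\cQ(n)\\ x^\eta<q\le x^\theta}}\frac1q .
$$
This proves the lemma with $c_1=c(1-\theta)/8$.
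\end{proof}

We have no control over which primes lie in $\cQ(n)$. The next lemma shows that none is needed: any set of primes of positive relative density contains many primes $q$ for which the numbers $q-1$ have a very large common factor.

\begin{lemma}\label{cluster}
Let $c_2>0$, let $M\ge1$ be an integer, and let $y\ge y_0(c_2,M)$. Every set of at least $c_2y/\log y$ primes in $(y,2y]$ contains distinct primes $q_1,\dots,q_M$ such that
$$
{\rm lcm}(q_1-1,\dots,q_M-1)\le2y\exp\big(M\sqrt{\log y}\big).
$$
\end{lemma}

\begin{proof}
Take $w:=(\log y)^2$ and $z:=\exp(\sqrt{\log y})$. The right-hand side of \eqref{sieve} is then $o(y/\log y)$. Hence at least $c_2y/(2\log y)$ primes $q$ of our set can be written as
$$
q=a\ell+1\qquad\text{with}\quad w<\ell\le z,\quad 1\le a\le2y/w .
$$
Choose one such representation for each of them. Some value of $a$ occurs at least
$$
\frac{c_2y}{2\log y}\cdot\frac{w}{2y}=\frac{c_2}{4}\log y\ge M
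$$
times. If $q_i=a\ell_i+1$ for $1\le i\le M$, then every $q_i-1$ divides $a\ell_1\cdots\ell_M$, which is at most $2yz^M$.
\end{proof}

We can now prove Theorem \ref{aux}. We may assume that $\varepsilon\le1$. Let $x$ and $\eta$ be as in Lemma \ref{many}, and put $M:=\lceil A/\eta\rceil$. The range $(x^\eta,x^\theta]$ is covered by $O(\log x)$ intervals $(y,2y]$ with $x^\eta\le y\le x^\theta$. By Lemma \ref{many}, one of them satisfies
$$
\big|\cQ(n)\cap(y,2y]\big|\gg\frac{y}{\log x}\ge\frac{\eta y}{\log y},
$$
where the implied constant depends only on $\theta$ and $\varepsilon$. Let $q_1,\dots,q_M$ be the primes which Lemma \ref{cluster} provides in this set, and put
$$
d:={\rm lcm}(q_1-1,\dots,q_M-1).
$$
Since $\theta(1+\varepsilon)<\theta+\varepsilon$, we have
$$
d\le2x^\theta\exp\big(M\sqrt{\log x}\big)\le L^{\theta+\varepsilon}
$$
for large $n$. Each $q_j-1$ is even and less than $2y$, so all prime factors of $d$ are at most $y$. Thus $q_i\nmid d$, and $q_i\in\cQ(n,d)$ for $1\le i\le M$. Finally
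$$
\prod_{q\in\cQ(n,d)}q\ge q_1\cdots q_M>x^{\eta M}\ge L^A .
$$
This proves Theorem \ref{aux}, and with it Theorem \ref{main} and Corollary \ref{cor}. \qed

\end{document}
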